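\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title{Commuting generalized scalar operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
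\subjclass{47B40, 47A11, 47A20, 47B20}
\keywords{Generalized scalar operators, subscalar operators, decomposable
operators, functional calculus, commuting extensions.}

\begin{document}

\begin{abstract}
We show that every finite commuting family of subscalar operators on a Hilbert
space, and in particular every finite commuting family of hyponormal operators,
extends to a commuting family of generalized scalar operators on a larger
Hilbert space. This is used to decide whether the sum and the product of two
commuting generalized scalar operators must be decomposable. They need not be:
there is such a pair $R,S$ on Hilbert space for which a polynomial in $R$ and
$S$ is decomposable only if it involves at most one of them. We also find the
exact H\"older exponent at which the answer changes on Banach spaces. Sums and
products of commuting operators with a $C^\alpha$ functional calculus are always
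decomposable if $\alpha\le\frac12$, and this fails for every $\alpha>\frac12$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An operator $T$ on a Banach space $X$ is called generalized scalar if there is a
continuous unital homomorphism $\Phi:C^\infty(\mC)\to B(X)$, known as a spectral
distribution, which takes the coordinate function to $T$. The class was
introduced by Foia\c{s} \cite{Fo} as an enlargement of the class of scalar-type
spectral operators, and one of its attractions is its behaviour under algebraic
operations. Sums and products of commuting spectral operators are spectral on
Hilbert space \cite{We}, but not on every Banach space \cite{Ka}. By contrast,
the sum and the product of two generalized scalar operators with commuting
spectral distributions are always generalized scalar \cite[Chapter~4]{CF}.

The difficulty is that commuting operators need not have commuting spectral
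distributions. A spectral distribution for $T$ is called regular if it commutes
with every operator which commutes with $T$. Albrecht \cite{Al1} found a
generalized scalar operator with no regular spectral distribution. To our
knowledge the first examples of commuting generalized scalar operators whose sum
and product leave the class are also his (see \cite{Al2}).

One may still ask whether the sum and the product of two commuting generalized
scalar operators must be \emph{decomposable}. This is the generalized scalar
case of the long-standing permanence problem of local spectral theory, for which
see \cite[Chapter~6]{LN} and \cite{MN}. It follows from work of Apostol
\cite{Ap} that the answer is yes if one of the operators has a regular spectral
distribution. Without that assumption, a theorem of Miller and Neumann \cite{MN}
shows that the sum and the product have the single-valued extension property. In
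the negative direction, Eschmeier \cite{Es} showed that commuting decomposable
operators need not form a decomposable system. We know of no published answer to
the question itself. In this paper we show that the answer is no, even on
Hilbert space, and that the sum and the product can fail Dunford's property~(C).

The main step is an extension theorem. An operator is subscalar if it is similar
to the restriction of a generalized scalar operator to a closed invariant
subspace. Subnormal operators are subscalar, and by a theorem of Putinar
\cite{Pu} so are all hyponormal operators. Abrahamse \cite{Ab} and Lubin
\cite{Lu} showed that commuting subnormal operators need not have commuting
normal extensions. We prove that for generalized scalar extensions there is no
obstruction at all: finitely many commuting subscalar operators on a Hilbert
space always have commuting generalized scalar extensions.

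Section~\ref{algebras} introduces the function algebras that we use, and
Section~\ref{subscalar} describes a canonical extension of a single operator.
This is the model of \cite{Pu} and \cite{EP}, which we combine with the
$\dbar$ exact sequence in the manner of Albrecht and Eschmeier \cite{AE}.

In Section~\ref{extension} we prove the extension theorem
(Theorem~\ref{hilbert-extension}). Each operator can be improved at the price of
adding a shift summand to each of the others. We repeat this operation
infinitely often, and show that the functional calculi stay bounded in the
limit.

Section~\ref{sums} applies the extension theorem to an explicit pair of weighted
shifts. The result (Theorem~\ref{counterexample}) is a commuting pair of
generalized scalar operators for which no holomorphic function involving both
operators is decomposable.

In Section~\ref{order} we examine how the answer depends on the order of the
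spectral distributions. For H\"older orders $\alpha$ we show that it is positive
on all Banach spaces precisely when $\alpha\le\frac12$
(Theorem~\ref{threshold}). Our Hilbert space examples need order greater than
$1$, and we do not determine the critical exponent in that setting.

All spaces are complex, $\mD$ is the open unit disc, and $z$ is the coordinate
function. For $0<\alpha<1$ we say that $T$ has a \emph{$C^\alpha$ functional
calculus} if it has a spectral distribution satisfying
$\norm{\Phi(f)}\le K\norm{f}_{C^\alpha(\Delta)}$ for some constant $K$ and some
closed disc $\Delta$. We write $X_T(F)$ for the set of vectors whose local
spectrum lies in the closed set $F\subseteq\mC$. The operator $T$ has
\emph{property}~(C) if all these subspaces are closed. It is \emph{decomposable}
if for every open cover $\{\Omega_1,\Omega_2\}$ of $\mC$ there are closed
invariant subspaces $X_1,X_2$ with $X=X_1+X_2$ and
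$\sigma(T|X_j)\subseteq\Omega_j$. We shall use the following standard facts from
\cite[Chapter~1]{LN}. Generalized scalar operators are decomposable, and
decomposable operators have property~(C). If $T$ has property~(C), then $X_T(F)$
is invariant under the commutant of $T$ and
\begin{equation}\label{restriction}
  \sigma\bigl(T|X_T(F)\bigr)\subseteq F .
\end{equation}

\section{The algebras $\cE$ and $\cO$}\label{algebras}

The construction will be carried out in two settings at once.
\begin{itemize}
\item[(H)] Fix $s>1$. A \emph{space} is a Hilbert space, $\otimes$ is the
Hilbert space tensor product, and finite direct sums carry the $\ell^2$ norm. We
let $\cE=H^s(\mD)$, the space of restrictions to $\mD$ of functions in the
Sobolev space $H^s(\mC)$, with the quotient norm.
\item[(B)] Fix $\frac12<\alpha<1$. A \emph{space} is a Banach space, $\otimes$
is the completed projective tensor product, and finite direct sums carry the
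$\ell^1$ norm. We let $\cE$ be the closure in $C^\alpha(\cD)$ of the polynomials
in $z$ and $\bar z$.
\end{itemize}
In both settings $\otimes$ is associative and commutative and distributes over
finite direct sums, all isometrically, and $\norm{A\otimes B}\le\norm A\norm B$
for bounded maps $A,B$. It also respects quotients: if $W_0$ is a closed
subspace of $W$, then $V\otimes(W/W_0)$ is isometrically the quotient of
$V\otimes W$ by the closed span of $\{v\otimes w: v\in V,\ w\in W_0\}$.

\begin{lem}\label{multiplication}
If $s>1$ and $0\le r\le s$, then pointwise multiplication extends to a bounded
map from the Hilbert space tensor product $H^s(\mD)\otimes H^r(\mD)$ to
$H^r(\mD)$.
\end{lem}

\begin{proof}
By passing to quotients, it is enough to prove this with $\mC$ in place of
$\mD$. Up to a constant, the image of a tensor $F$ has Fourier transform
$\int\widehat F(\eta,\xi-\eta)\,d\eta$. Write $\jap\xi=(1+\abs\xi^2)^{1/2}$. By
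the Cauchy--Schwarz inequality it suffices to bound
\[
  \int_{\mC}\jap{\xi}^{2r}\jap{\eta}^{-2s}\jap{\xi-\eta}^{-2r}\,d\eta
\]
uniformly in $\xi$. Where $\abs{\xi-\eta}\ge\abs\xi/2$ the integrand is
$O(\jap\eta^{-2s})$. Elsewhere $\abs\eta\ge\abs\xi/2\ge\abs{\xi-\eta}$, and the
integrand is $O(\jap{\xi-\eta}^{-2s})$. Both bounds are integrable as $s>1$.
\end{proof}

Thus multiplication $\cE\otimes\cE\to\cE$ is bounded in both settings. Let $\cO$
be the closure in $\cE$ of the polynomials in $z$. By an \emph{$\cE$-module} we
mean a space $W$ with a unital action of $\cE$ which extends to a bounded map
$\cE\otimes W\to W$. We define \emph{$\cO$-modules} in the same way. Closed
submodules, quotients and finite direct sums of modules are modules, and so is
the tensor product of a module with any space. An $\cO$-module structure is
determined by the operator by which $z$ acts.

The subalgebra $\cO$ is not an ideal of $\cE$. Everything that follows rests on
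the fact that $\cE/\cO$ is nevertheless an $\cE$-module.

\begin{prop}\label{quotient-module}
The subspace $\cO$ has a closed complement $\cN$ in $\cE$. The space $\cE/\cO$
has an $\cE$-module structure, written $*$, for which $z*[u]=[zu]$.
\end{prop}

\begin{proof}
Consider first setting (H), where the first statement is automatic. The map
$\dbar:H^s(\mD)\to H^{s-1}(\mD)$ is bounded. It is onto, as one sees by
extending a function to a compactly supported element of $H^{s-1}(\mC)$,
convolving with $1/(\pi z)$, and using elliptic regularity. Its kernel is $\cO$,
since a holomorphic $u\in H^s(\mD)$ is the limit of its dilates $u(\rho z)$ as
$\rho\uparrow1$, and each of these is the limit of its Taylor series. So $\dbar$
induces an isomorphism $\cE/\cO\to H^{s-1}(\mD)$ which commutes with
multiplication by $z$. Now apply Lemma~\ref{multiplication} with $r=s-1$.

In setting (B), let $\Pi u$ be the Cauchy integral of the boundary values of
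$u$. The operator $\Pi$ is bounded on $C^\alpha(\cD)$ \cite[Chapter~I]{Ve} and
fixes the functions which are holomorphic in $\mD$. It takes $z^j\bar z^k$ to
$z^{j-k}$ if $j\ge k$ and to $0$ otherwise. Hence it projects $\cE$ onto $\cO$.

For polynomials $f,u$ in $z$ and $\bar z$, put $f*[u]=[v]$, where $v$ is any
polynomial with $\dbar v=f\,\dbar u$. This defines a unital action at the level
of polynomials, with $z*[u]=[zu]$. It extends as required once we know that
$\norm{[v]}$ is bounded for $\norm f,\norm u\le1$. It is enough to find
$w\in C^\alpha(\cD)$ of bounded norm with $\dbar w=f\,\dbar u$ in $\mD$, for
then $v-\Pi v=w-\Pi w$.

We use the argument behind Young's integral \cite{Yo}. Extend $f$ and $u$ from
$\cD$ to functions of bounded $C^\alpha$ norm supported in $2\mD$. Let $f_j,u_j$
be their mollifications at scale $2^{-j}$, $j\ge0$. Then
$\norm{u_j-u}_\infty=O(2^{-j\alpha})$ and
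$\norm{\nabla u_j}_\infty=O(2^{j(1-\alpha)})$, and likewise for $f$. We have
\[
  f_{j+1}\dbar u_{j+1}-f_j\dbar u_j=\dbar w_j+h_j,
\]
where
\[
  w_j=f_j(u_{j+1}-u_j),\qquad
  h_j=(f_{j+1}-f_j)\dbar u_{j+1}-(u_{j+1}-u_j)\dbar f_j .
\]
Since $\norm{w_j}_\infty=O(2^{-j\alpha})$ and
$\norm{\nabla w_j}_\infty=O(2^{j(1-\alpha)})$, the estimate
\begin{equation}\label{dyadic}
  \sum_{j\ge0}\min\bigl\{2^{-j\alpha},\,2^{j(1-\alpha)}\delta\bigr\}
  =O(\delta^\alpha)\qquad(\delta>0),
\end{equation}
valid for each $\alpha\in(0,1)$, shows that $\sum w_j$ has bounded $C^\alpha$
norm. Also $\norm{h_j}_\infty=O(2^{j(1-2\alpha)})$, which is summable because
$\alpha>\frac12$. So $h=f_0\dbar u_0+\sum h_j$ is bounded and supported in a
fixed disc, and its convolution $w'$ with $1/(\pi z)$ has bounded $C^\alpha$
norm \cite[Chapter~I]{Ve}. As $f_j\dbar u_j\to f\,\dbar u$ locally uniformly in
$\mD$, we may take $w=w'+\sum w_j$.
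\end{proof}

\section{$\cE$-subscalar operators: definition and examples}\label{subscalar}

Let $T$ be an operator on a space $X$. Write $\widehat X$ for the quotient of
$\cE\otimes X$ by the closed span of the elements
\begin{equation}\label{relations}
  zf\otimes x-f\otimes Tx,\qquad f\in\cE,\ x\in X .
\end{equation}
This is an $\cE$-module under multiplication in the first factor. The map
$\iota:X\to\widehat X$, $x\mapsto[1\otimes x]$, intertwines $T$ with the action
of $z$.

\begin{defn}
The operator $T$ is \emph{$\cE$-subscalar} if $\iota$ has a bounded left
inverse.
\end{defn}

In this case we identify $X$ with $\iota(X)$. It is a complemented subspace of
$\widehat X$ and an $\cO$-submodule.

\begin{ex}\label{ex-banach}
In setting (B), every subnormal contraction $T$ on a Hilbert space $X$ is
$\cE$-subscalar. Let $N$ be a normal contraction extending $T$ and let $P$ be
the orthogonal projection onto $X$. The map $f\otimes x\mapsto Pf(N)x$ is
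bounded on $\cE\otimes X$ and annihilates the elements \eqref{relations}, so it
induces a left inverse of $\iota$.
\end{ex}

\begin{ex}\label{ex-hilbert}
In setting (H), suppose that $T$ is similar to the restriction of an operator on
a Banach space $W$ with a spectral distribution satisfying
$\norm{\Phi(f)}\le K\norm f_{C^m(\cD)}$. We claim that $T$ is $\cE$-subscalar if
$s>m+1$.

Regard $X$ as a subspace of $W$, and extend $\Phi$ by continuity to
$\cE\subseteq C^m(\cD)$. Let $e_k$, $k\in\mZ^2$, be the characters of the torus
$\mC/(4\mZ+4i\mZ)$. For vectors $x_k\in X$ we have
\[
  \Bigl\lVert\sum_k\Phi(e_k)x_k\Bigr\rVert
  \le K'\sum_k\jap k^{m}\norm{x_k}
  \le K''\Bigl(\sum_k\jap k^{2s}\norm{x_k}^2\Bigr)^{1/2}.
\]
There is a bounded extension operator from $H^s(\mD)$ to $H^s$ of the torus, so
it follows that $f\otimes x\mapsto\Phi(f)x$ is bounded from $\cE\otimes X$ to
$W$. This map annihilates the elements \eqref{relations} and takes $1\otimes x$
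to $x$. Hence $\iota$ is bounded below. As $\widehat X$ is a Hilbert space,
$\iota$ has a bounded left inverse.

Taking $m=0$, we see that subnormal contractions are $\cE$-subscalar for every
$s>1$.
\end{ex}

\begin{lem}\label{hull-quotient}
If $T$ is $\cE$-subscalar, then $\widehat X/X$ has an $\cE$-module structure $*$
in which $z$ acts by the operator induced from $\widehat X$.
\end{lem}

\begin{proof}
The kernel of $\cE\otimes X\to\widehat X/X$ is the closed span of $1\otimes X$
and the elements \eqref{relations}. By induction it contains each
$z^k\otimes x$, and hence it contains $\cO\otimes X$. So $\widehat X/X$ is the
quotient of $(\cE/\cO)\otimes X$ by the closed span of the elements
$(z*u)\otimes x-u\otimes Tx$, where $u\in\cE/\cO$ and $x\in X$. Since $\cE$ is
commutative, this span is a submodule for the action of
Proposition~\ref{quotient-module}.
\end{proof}

\section{Extension theorems}\label{extension}

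Fix one of the two settings, and let $T_1,\dots,T_d$ ($d\ge2$) be commuting
$\cE$-subscalar operators on a space $X$.

Call a space $Z$ an \emph{$\cO^d$-module} if it carries $d$ commuting
$\cO$-module structures. We denote the $d$ operators by which $z$ acts by
$T_1,\dots,T_d$ in every case. Take $d$ copies of $\cO$, labelled $1,\dots,d$,
and let $\cO_i$ be the tensor product of those with label different from $i$.
Composing the corresponding $d-1$ actions gives a bounded map
$\cO_i\otimes Z\to Z$, which we write as $h\otimes y\mapsto h(T)y$. If $P$ is an
$\cE$-module, then $\cO_i\otimes P$ is an $\cO^d$-module: $T_i$ acts as $z$ on
$P$, and for $k\ne i$, $T_k$ multiplies the factor labelled $k$ by $z$.

We first define the spaces that will be needed. Let $L_0=X$. For each $i$ let
$D_{0,i}=G_{0,i}=X$, let $P_{0,i}$ be the module $\widehat X$ formed from $T_i$,
and let $A_{0,i}$ be a closed complement of $X$ in $P_{0,i}$. Given the spaces
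$A_{n,i}$, put
\[
  M_{n,i}=\cO_i\otimes A_{n,i},\qquad
  L_{n+1}=\bigoplus_{k=1}^d M_{n,k},\qquad
  D_{n+1,i}=\bigoplus_{k\ne i}M_{n,k}.
\]
Every summand of $D_{n+1,i}$ has, within $\cO_k$, a factor labelled $i$. Taking
this factor out, we write $D_{n+1,i}=\cO\otimes G_{n+1,i}$, and we identify
$G_{n+1,i}$ with $1\otimes G_{n+1,i}$. Finally put
\[
  P_{n+1,i}=\cE\otimes G_{n+1,i},\qquad A_{n+1,i}=\cN\otimes G_{n+1,i}.
\]

For every $n\ge0$, then, $P_{n,i}$ is an $\cE$-module, whose action we denote by
a dot. It is the topological direct sum of the $\cO$-submodule $D_{n,i}$ and the
subspace $A_{n,i}$. By Lemma~\ref{hull-quotient} if $n=0$, and by
Proposition~\ref{quotient-module} if $n\ge1$, the space
$A_{n,i}\cong P_{n,i}/D_{n,i}$ has an $\cE$-module structure $*$ such that
\begin{equation}\label{two-actions}
  z\cdot a-z*a\in D_{n,i},\qquad a\in A_{n,i}.
\end{equation}
We use the same symbols for the induced actions on $\cO_i\otimes P_{n,i}$ and on
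its subspace $M_{n,i}$ respectively. Let
\[
  Z_n=L_0\oplus\dots\oplus L_n,\qquad Z_\infty=\bigcup_{n\ge0}Z_n .
\]

\begin{lem}\label{tower}
The $\cO^d$-module structure of $X$ can be extended successively to
$Z_1,Z_2,\dots$ in such a way that, for all $n$ and $i$,
\begin{enumerate}
\item $T_iy=z\cdot y$ for $y\in D_{n,i}$;
\item the map $J_{n,i}:\cO_i\otimes P_{n,i}\to Z_{n+1}$ given by
\[
  J_{n,i}\bigl(h\otimes(y+a)\bigr)=h(T)y+h\otimes a,
  \qquad y\in D_{n,i},\ a\in A_{n,i},
\]
is a map of $\cO^d$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
Condition (1) holds for $n=0$. Suppose that $Z_n$ has been made into a module
and that (1) holds for this $n$. Consider the module
\[
  \cM=Z_n\oplus\bigoplus_{i=1}^d\cO_i\otimes P_{n,i}
  \quad\text{and its submodule}\quad
  \cM_0=Z_n\oplus\bigoplus_{i=1}^d\cO_i\otimes D_{n,i}.
\]
As a space, $\cM=\cM_0\oplus L_{n+1}$. Let $J:\cM\to Z_{n+1}$ be the identity on
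$Z_n$ and $J_{n,i}$ on the other summands. Then $J$ is the identity on
$L_{n+1}$, and by (1) it restricts to a module map from $\cM_0$ onto $Z_n$. So
$J$ is onto, and $\ker J=\ker(J|\cM_0)$ is a closed submodule. Give
$Z_{n+1}\cong\cM/\ker J$ the quotient module structure. This extends the
structure of $Z_n$ and satisfies (2).

If $k\ne i$, then $T_i$ acts on $M_{n,k}\subseteq\cM$ by multiplying the factor
labelled $i$ by $z$. Since $J$ is the identity on $M_{n,k}$, the same is true in
$Z_{n+1}$. This is (1) for $n+1$.
\end{proof}

We now have commuting operators $T_1,\dots,T_d$ on $Z_\infty$, and the next task
is to give each of them a functional calculus. Fix $i$ and drop it from the
notation for the spaces and for $J_{n,i}$. We identify $P_n$ with
\[
  J_n(1\otimes P_n)=D_n\oplus(1\otimes A_n)\subseteq L_n\oplus L_{n+1}.
\]
By Lemma~\ref{tower}, $T_i$ acts on this subspace as $z$ does on $P_n$. Put
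$W_0=\{0\}$ and $W_{n+1}=Z_n\oplus M_n$, so that
\[
  Z_n=W_n\oplus D_n\subseteq W_n\oplus P_n\subseteq W_{n+1}\subseteq Z_{n+1}.
\]
When $n=0$, a tensor $f\otimes b$ with $f\in\cE$ and $b\in G_0$ will stand for
its class in $P_0$.

\begin{lem}\label{calculus}
There is an action $\Phi_i$ of $\cE$ on $Z_\infty$ with $\Phi_i(z)=T_i$ which
makes every $W_n$ an $\cE$-module. It satisfies
\begin{align}
  \Phi_i(f)y&=f\cdot y, && y\in P_n,\label{on-P}\\
  \Phi_i(f)c&=f*c+E_n(f\cdot c-f*c), && c\in M_n,\label{on-M}
\end{align}
where $E_n:\cO_i\otimes P_n\to W_n\oplus P_n$ is the bounded map determined by
\begin{equation}\label{def-E}
  E_n(h\otimes f\otimes b)=\Phi_i(f)\,h(T)b,
  \qquad h\in\cO_i,\ f\in\cE,\ b\in G_n .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\Phi_i$ has been defined on $W_n$. Using \eqref{on-P}, we make
$W_n\oplus P_n$ an $\cE$-module in which $z$ acts as $T_i$. This module contains
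$Z_n$, so \eqref{def-E} defines a bounded map. (If $n=0$, the map respects the
relations \eqref{relations} because $h(T)$ commutes with $T_i$.) Clearly
\begin{equation}\label{E-linear}
  E_n(f\cdot v)=\Phi_i(f)E_nv,\qquad v\in\cO_i\otimes P_n .
\end{equation}

The maps $E_n$ and $J_n$ agree on $\cO_i\otimes G_n$, and both intertwine $z$
with $T_i$. Since $G_n$ generates $D_n$ as an $\cO$-module, they agree on
$\cO_i\otimes D_n$. By \eqref{on-P} they also agree on $1\otimes P_n$. Thus
$Q=J_n-E_n$ vanishes on these two subspaces. For $c\in M_n$ we have
$Qc=c-E_nc$, and by \eqref{two-actions}
\begin{equation}\label{Q-intertwines}
  T_iQc=Q(z\cdot c)=Q(z*c).
\end{equation}

Let $\cO_i'$ be a closed complement of $\mC1$ in $\cO_i$, and let
$M_n'=\cO_i'\otimes A_n$. This is an $\cE$-module under $*$, and
$W_{n+1}=W_n\oplus P_n\oplus M_n'$. As $E_n$ takes its values in
$W_n\oplus P_n$, the map
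\[
  (W_n\oplus P_n)\oplus M_n'\to W_{n+1},\qquad (y,c)\mapsto y+Qc,
\]
is an isomorphism. Use it to transfer the direct sum of the two $\cE$-module
structures to $W_{n+1}$. This extends $\Phi_i$, and by \eqref{Q-intertwines} we
still have $\Phi_i(z)=T_i$.

By construction $\Phi_i(f)Qc=Q(f*c)$ for $c\in M_n'$. The same holds for
$c\in1\otimes A_n$, where both sides vanish. Writing $c=Qc+E_nc$ and using
\eqref{E-linear}, we obtain \eqref{on-M}.
\end{proof}

No commutation between $\Phi_i$ and $T_k$ is asserted for $k\ne i$. To complete
the construction we need a single norm in which all the actions $\Phi_i$ are
bounded.

\begin{lem}\label{estimate}
There are constants $t\in(0,1)$ and $\kappa$ with the following property. For
all $i$ and all $f\in\cE$, the component of $\Phi_i(f)$ from $L_n$ to $L_m$ has
norm at most $\kappa\,t^{m-n}\norm f$, and it vanishes if $m>n+1$.
\end{lem}

\begin{proof}
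The last statement holds because $L_n\subseteq W_{n+1}\subseteq Z_{n+1}$.

Let $0<t<1$. Given a space $U$ and a bounded map $F$ from $U\otimes L_n$ into
some $Z_N$, let $F_m$ be its component in $L_m$ and put
\[
  \abs F=\sum_m t^{\,n-m}\norm{F_m}.
\]
This quantity is submultiplicative in the following sense. If $F'$ is defined on
$U'\otimes Z_N$ and its restriction to each $U'\otimes L_m$ satisfies
$\abs{F'}\le\lambda$, then $\abs{F'\circ(I\otimes F)}\le\lambda\abs F$.

Let $\gamma_n$ be the largest value of $\abs{\,\cdot\,}$ for the $d$ actions of
$\cO$, restricted to the spaces $\cO\otimes L_m$ with $m\le n$. Let $\beta_n$ be
the corresponding maximum for the $d$ actions $\Phi_i$ of $\cE$. Since $Z_n$ is
an $\cO^d$-module, the map $h\otimes y\mapsto h(T)y$ on $\cO_i\otimes L_n$
satisfies $\abs{\,\cdot\,}\le\gamma_n^{d-1}$. By \eqref{def-E} it follows that
\begin{equation}\label{E-bound}
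  \sum_m t^{\,n-m}\norm{(E_n)_m}\le K\gamma_n^{d-1}\beta_n .
\end{equation}
(For $n=0$, passing to the quotient does not change the norms of the
components.) Here and below $K\ge1$ denotes a constant which does not depend on
$n$, $i$ or $t$. Such a constant bounds the two actions $\cdot$ and $*$, the
maps associated with the decomposition $P_n=D_n\oplus A_n$, and the maps
$b\mapsto1\otimes b$ and $a\mapsto 1\otimes a$. Indeed, for $n\ge1$ each of
these is a fixed map tensored with an identity.

We estimate the $i$th actions on the two summands of
$L_{n+1}=D_{n+1}\oplus M_n$. On $D_{n+1}$ the algebra $\cO$ acts by
multiplication. On $M_n$ it acts by $g\otimes c\mapsto J_n(g\cdot c)$. The
component of $g\cdot c$ in $M_n$ is left unchanged by $J_n$, while its component
in $\cO_i\otimes D_n$ is sent into $Z_n$ by $h\otimes y\mapsto h(T)y$. The
latter term gains a factor $t$, since $c$ lies in $L_{n+1}$ whereas
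$D_n\subseteq L_n$. Hence
\[
  \gamma_0\le K,\qquad
  \gamma_{n+1}\le\max\bigl\{\gamma_n,\ K+Kt\gamma_n^{d-1}\bigr\}.
\]
By \eqref{on-P}, $\Phi_i$ maps each $D_m$ into $L_m\oplus L_{m+1}$ and
contributes at most $K/t$ there. On $M_n$ we use \eqref{on-M} and
\eqref{E-bound}, and again gain a factor $t$. After enlarging $K$ we get
\[
  \beta_0\le K/t,\qquad
  \beta_{n+1}\le\max\bigl\{\beta_n,\ K/t+Kt\gamma_n^{d-1}\beta_n\bigr\}.
\]
Choose $t$ so that $Kt(2K)^{d-1}\le\frac12$. By induction $\gamma_n\le2K$ and
$\beta_n\le2K/t$ for all $n$, so we may take $\kappa=2K/t$.
\end{proof}

\begin{thm}\label{general-extension}
In either setting, let $T_1,\dots,T_d$ be commuting $\cE$-subscalar operators on
a space $X$. Then there are a space $Y$ containing $X$ isometrically and bounded
unital homomorphisms $\Phi_1,\dots,\Phi_d:\cE\to B(Y)$ such that the operators
$\Phi_i(z)$ commute and $\Phi_i(z)|X=T_i$. If $X$ is separable, then so is $Y$.
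\end{thm}

\begin{proof}
With $t$ as in Lemma~\ref{estimate}, let $Y$ be the completion of $Z_\infty$ in
the norm
\[
  \Bigl\lVert\sum_n y_n\Bigr\rVert
  =\Bigl(\sum_n(2/t)^{2n}\norm{y_n}^2\Bigr)^{1/2},\qquad y_n\in L_n .
\]
In setting (H) this is a Hilbert space. For the new norm, the component of
$\Phi_i(f)$ from $L_n$ to $L_m$ has norm at most $\kappa2^{m-n}\norm f$. Summing
over the diagonals $m-n\le1$ gives $\norm{\Phi_i(f)}\le4\kappa\norm f$. The
algebraic identities extend from $Z_\infty$ to $Y$ by continuity. If $X$ is
separable, then so is every $L_n$.
\end{proof}

Restriction to $\mD$ is a continuous homomorphism from $C^\infty(\mC)$ to $\cE$.
The operators $\Phi_i(z)$ are therefore generalized scalar, and in setting (B)
they have a $C^\alpha$ functional calculus. Their spectra lie in $\cD$.

\begin{thm}\label{hilbert-extension}
Commuting operators $T_1,\dots,T_d$ on a Hilbert space extend to commuting
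generalized scalar operators on a larger Hilbert space if and only if each $T_i$
is subscalar.
\end{thm}

\begin{proof}
Necessity is clear. For the converse we may assume that $d\ge2$, by adjoining
the zero operator. By continuity, each of the $d$ spectral distributions
involved is bounded by a $C^m$ norm on some disc. After multiplying the
operators by a small positive constant, we may take the disc to be $\cD$ and use
the same $m$ for all of them. Now apply Example~\ref{ex-hilbert} and
Theorem~\ref{general-extension} in setting (H), with $s>m+1$.
\end{proof}

Since hyponormal operators are subscalar \cite{Pu}, we obtain a version of
Putinar's theorem for several operators.

\begin{cor}
Any finite family of commuting hyponormal operators extends to a family of
commuting generalized scalar operators on a Hilbert space.
\end{cor}

\section{Sums and products}\label{sums}

It remains to find commuting subnormal operators whose sum and product have no
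decomposable extension. As in \cite{Lu}, we use weighted shifts in two
variables.

\begin{ex}\label{shifts}
Take a Hilbert space with orthonormal basis $\{e_{j,k}\}_{j,k\ge0}$. For
$0<q\le1$ let
\[
  U_qe_{j,k}=q^ke_{j+1,k},\qquad V_qe_{j,k}=q^je_{j,k+1}.
\]
Each of these contractions is a direct sum of multiples of the unilateral shift,
and so is subnormal. Moreover
\[
  U_qV_qe_{j,k}=q^{j+k+1}e_{j+1,k+1}=V_qU_qe_{j,k},
\]
so that $\norm{(U_qV_q)^n}=q^{n^2}$. If $q<1$, every character of the closed
unital algebra generated by $U_q$ and $V_q$ therefore takes $(U_q,V_q)$ to a
point of
\[
  \Sigma=\{(\zeta,\eta)\in\cD\times\cD:\zeta\eta=0\}.
\]

Let $U$ and $V$ be the direct sums of the $U_q$ and of the $V_q$ over
$q=1-1/n$, $n\ge2$. If $\abs\zeta=\abs\eta=1$, then the unit vector
\[
  x_N=N^{-1}\sum_{0\le j,k<N}\bar\zeta^{\,j}\bar\eta^{\,k}e_{j,k}
\]
satisfies $\norm{(U_1-\zeta)x_N}=\norm{(V_1-\eta)x_N}=\sqrt{2/N}$. Placing $x_N$
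in a summand with $q$ close enough to $1$, we see that $(\zeta,\eta)$ is a joint
approximate eigenvalue of $(U,V)$.

Finally let
\[
  R_0=\bigoplus_{a,b,r}(aI+rU),\qquad S_0=\bigoplus_{a,b,r}(bI+rV),
\]
where the sums are over all $a,b\in\mQ+i\mQ$ and all rational $r>0$ with
$\max\{\abs a,\abs b\}+r\le1$. Then $R_0$ and $S_0$ are commuting subnormal
contractions on a separable Hilbert space.
\end{ex}

In the rest of this section $F$ denotes a function which is holomorphic on
$\rho\mD\times\rho\mD$ for some $\rho>1$. If $R$ and $S$ commute and have
spectra in $\cD$, then $F(R,S)$ is defined by its power series.

\begin{prop}\label{fails-C}
Let $R$ and $S$ be commuting extensions of $R_0$ and $S_0$ to a Banach space
$Y$, with spectra in $\cD$. If $F$ depends on both of its variables, then
$F(R,S)$ does not have property~{\rm(C)}.
\end{prop}

\begin{proof}
Neither partial derivative of $F$ vanishes identically. We can therefore choose
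$a,b\in\mD\cap(\mQ+i\mQ)$ so that their values $\mu$ and $\nu$ at $(a,b)$ are
both nonzero. Uniformly for $\zeta,\eta\in\cD$,
\[
  F(a+r\zeta,b+r\eta)=F(a,b)+r(\mu\zeta+\nu\eta)+O(r^2).
\]
Fix $\tau$ with $\max\{\abs\mu,\abs\nu\}<\tau<\abs\mu+\abs\nu$, and let $\Delta$
be the closed disc with centre $F(a,b)$ and radius $r\tau$. If the rational
number $r>0$ is small enough, then $F(a+r\zeta,b+r\eta)\in\Delta$ for all
$(\zeta,\eta)\in\Sigma$, while for some $\zeta,\eta$ of modulus one
\[
  \lambda=F(a+r\zeta,b+r\eta)\notin\Delta .
\]

Let $T=F(R,S)$ and let $H\subseteq Y$ be the summand indexed by $(a,b,r)$. Then
$T|H$ is the direct sum of the operators $F(aI+rU_q,bI+rV_q)$. By
Example~\ref{shifts} each of these has its spectrum in $\Delta$, so
$Y_T(\Delta)$ contains a dense subspace of $H$. If $T$ had property~(C), then
$Y_T(\Delta)$ would contain $H$. But $\lambda$ is an approximate eigenvalue of
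$T|H$, again by Example~\ref{shifts}, and this contradicts \eqref{restriction}.
\end{proof}

\begin{thm}\label{counterexample}
Let $s>1$. There are commuting generalized scalar operators $R$ and $S$ on a
separable Hilbert space, each with a bounded $H^s(\mD)$ functional calculus,
such that for every $F$ the following are equivalent.
\begin{enumerate}
\item $F(R,S)$ is generalized scalar,
\item $F(R,S)$ is decomposable,
\item $F(R,S)$ has property~{\rm(C)},
\item $F$ depends on at most one of its variables.
\end{enumerate}
In particular neither $R+S$ nor $RS$ is decomposable. For each
$\alpha\in(\frac12,1)$, the same equivalences hold for some commuting pair of
operators on a separable Banach space, each with a $C^\alpha$ functional
calculus.
\end{thm}

\begin{proof}
By Examples~\ref{ex-banach} and~\ref{ex-hilbert}, $R_0$ and $S_0$ are
$\cE$-subscalar in either setting. Let $R$ and $S$ be the extensions given by
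Theorem~\ref{general-extension}. The implications
(1)$\Rightarrow$(2)$\Rightarrow$(3) hold for all operators, and
(3)$\Rightarrow$(4) is Proposition~\ref{fails-C}. If $F$ depends only on its
first variable, say, then $f\mapsto\Phi_1(f\circ F)$ is a spectral distribution
for $F(R,S)$.
\end{proof}

\section{The order of the functional calculus}\label{order}

The hypothesis $\alpha>\frac12$ was used only once, in
Proposition~\ref{quotient-module}. We now show that it cannot be weakened. The
first step is a Fuglede theorem. Its proof combines Rosenblum's argument for
normal operators \cite{Ro} with a lacunary series of the kind used in \cite{Yo}.

\begin{lem}\label{fuglede}
Let $\Phi$ be a spectral distribution for $R\in B(X)$ such that
$\norm{\Phi(f)}\le K\norm f_{C^{1/2}(\Delta)}$ for some closed disc $\Delta$.
Then $\Phi$ is regular.
\end{lem}

\begin{proof}
Let $A$ commute with $R$, and put $R'=\Phi(\bar z)$. For $\lambda\in\mC$ the
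function $g_\lambda=\exp(\lambda\bar z-\bar\lambda z)$ has modulus one, and its
$C^{1/2}$ norm is $O((1+\abs\lambda)^{1/2})$. So the entire function
\[
  \Theta(\lambda)=e^{\lambda R'}Ae^{-\lambda R'}
  =\Phi(g_\lambda)A\,\Phi(\overline{g_\lambda})
\]
is $O(1+\abs\lambda)$. By Liouville's theorem $\Theta(\lambda)=A+\lambda N$,
where $N=R'A-AR'$.

For a choice of signs $\varepsilon_1,\dots,\varepsilon_n$, let
$f=\sum_{j=1}^n\varepsilon_j2^{-j/2}g_{2^j}$. By \eqref{dyadic} with
$\alpha=\frac12$, the $C^{1/2}$ norm of $f$ is bounded independently of $n$ and
of the signs. The average of $\Phi(f)A\,\Phi(\bar f)$ over all choices of signs
is
\[
  \sum_{j=1}^n2^{-j}\Theta(2^j)=(1-2^{-n})A+nN .
\]
As this is bounded in $n$, we have $N=0$. Thus $A$ commutes with $\Phi(z)$ and
$\Phi(\bar z)$. The polynomials in $z$ and $\bar z$ are dense in
$C^\infty(\mC)$, so $A$ commutes with the whole range of $\Phi$.
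\end{proof}

The next result is essentially due to Apostol \cite{Ap}. We include a short
proof, for which we recall some further facts from \cite[Chapters~1 and~2]{LN}.
A spectral distribution $\Phi$ for $R$ is supported in $\sigma(R)$, and
$\Phi(f)X\subseteq X_R(\supp f)$. If $S$ is decomposable, then so is $S^*$, and
$X=\sum_kX_S(F_k)$ for any finite family of closed sets $F_k$ whose interiors
cover $\sigma(S)$. An operator $T$ has \emph{property}~$(\delta)$ if, for each
open cover $\{\Omega_1,\Omega_2\}$ of $\mC$, every vector is a sum $x_1+x_2$
where $x_j=(T-\lambda)u_j(\lambda)$ for some holomorphic function
$u_j:\mC\setminus\overline{\Omega_j}\to X$. If both $T$ and $T^*$ have
property~$(\delta)$, then $T$ is decomposable (see also \cite{AE}).

\begin{prop}\label{apostol}
Suppose that $S\in B(X)$ is decomposable and commutes with the range of some
spectral distribution $\Phi$ for $R$. Then $p(R,S)$ is decomposable for every
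polynomial $p$ in two variables.
\end{prop}

\begin{proof}
Let $T=p(R,S)$ and let $\{\Omega_1,\Omega_2\}$ be an open cover of $\mC$. Cover
$\sigma(R)$ and $\sigma(S)$ by the interiors of finitely many closed discs
$\Delta_j$ and $\Delta_k'$ respectively, so small that each set
$p(\Delta_j\times\Delta_k')$ lies in $\Omega_1$ or in $\Omega_2$. Choose smooth
functions $\chi_j$, supported in $\Delta_j$, whose sum is $1$ near $\sigma(R)$.

The closed subspace $X_{jk}=X_R(\Delta_j)\cap X_S(\Delta_k')$ is invariant under
$R$ and $S$. It contains $\Phi(\chi_j)X_S(\Delta_k')$, because $\Phi(\chi_j)$
commutes with $S$. Hence $X=\sum_{j,k}X_{jk}$. By \eqref{restriction} and the
spectral radius formula, the restrictions of $R$ and $S$ to $X_{jk}$ have their
spectra in $\Delta_j$ and $\Delta_k'$. So
$\sigma(T|X_{jk})\subseteq p(\Delta_j\times\Delta_k')$, and it follows that $T$
has property~$(\delta)$. The same argument applies to $R^*$, $S^*$ and the
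spectral distribution $f\mapsto\Phi(f)^*$, so $T^*$ has property~$(\delta)$ as
well.
\end{proof}

\begin{thm}\label{threshold}
Let $0<\alpha<1$. The following are equivalent.
\begin{enumerate}
\item $R+S$ is decomposable whenever $R$ and $S$ are commuting Banach space
operators, each with a $C^\alpha$ functional calculus;
\item $RS$ is decomposable for every such pair;
\item $\alpha\le\frac12$.
\end{enumerate}
\end{thm}

\begin{proof}
If $\alpha\le\frac12$, then a $C^\alpha$ functional calculus is also a $C^{1/2}$
functional calculus, and (1) and (2) follow from Lemma~\ref{fuglede} and
Proposition~\ref{apostol}. If $\alpha>\frac12$, then both fail by
Theorem~\ref{counterexample}.
\end{proof}

Proposition~\ref{apostol} also shows that, for the pairs in
Theorem~\ref{counterexample}, no spectral distribution for $R$ commutes with
$S$. This gives the following refinement of Albrecht's example \cite{Al1}.

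\begin{cor}
There is a generalized scalar operator on Hilbert space with no regular spectral
distribution. For $0<\alpha<1$, there is a Banach space operator which has a
$C^\alpha$ functional calculus but no regular spectral distribution if and only
if $\alpha>\frac12$.
\end{cor}

On Hilbert space our construction requires $H^s(\mD)$ to be an algebra, and this
forces $s>1$. It therefore says nothing about H\"older exponents between
$\frac12$ and $1$ there.

\begin{quest}
Let $\frac12<\alpha<1$. Is the sum of two commuting Hilbert space operators,
each with a $C^\alpha$ functional calculus, necessarily decomposable?
\end{quest}

The proof of Theorem~\ref{general-extension} uses a complement for $X$ in
$\widehat X$. For a subscalar operator on a general Banach space we do not know
how to dispense with this.

\begin{quest}
Does every finite commuting family of subscalar operators on a Banach space
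extend to a commuting family of generalized scalar operators?
\end{quest}

\end{document}
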